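\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\W}{\mathbb{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Soliton degeneration and the degree of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $n$-dimensional Fano manifold has
$c_1^n\leq(n+1)^{3n^2}$ and $\alpha$-invariant at least $(n+1)^{-3n}$.
The degree bound of Koll\'ar, Miyaoka and Mori is doubly exponential in
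$n$, while these bounds are optimal up to a factor $O(\log n)$ in the
exponent. The proof degenerates the manifold to a possibly singular
K\"ahler-Ricci soliton and counts sections at a maximum point of the
potential. We also obtain explicit estimates for compact K\"ahler-Ricci
solitons, and show that projective space has the largest Perelman entropy
among them.
\end{abstract}

\maketitle

\section{Introduction}

Fano manifolds of a given dimension $n$ form a bounded family, by the work
of Campana \cite{Ca} and Koll\'ar, Miyaoka and Mori \cite{KMM}. The heart of
this theorem is an upper bound for the degree $c_1(M)^n$. For Picard number
one the bound has the form $n^{O(n)}$, cf. \cite{Na, Ko}. In general one
has to smooth long chains of rational curves, and the outcome is
\begin{equation}\label{e11}
c_1(M)^n\leq\Big(3(2^n-1)(n+1)^{(n+1)(2^n-1)}\Big)^n;
\end{equation}
see \cite[Chapter V]{Ko} and \cite{De}. Doubly exponential degrees do occur
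for Gorenstein toric Fano varieties \cite{Ni}. To our knowledge, it has
remained open whether they occur for smooth ones.

Boundedness is also the basis of the compactness theory of K\"ahler-Ricci
solitons, that is, of K\"ahler metrics $\omega\in2\pi c_1(M)$ with
\begin{equation}\label{e12}
Ric(\omega)+\sqrt{-1}\partial\bar\partial u=\omega,\qquad
\nabla_i\nabla_ju=0.
\end{equation}
Tian and Z.~L. Zhang \cite{TZ} proved subconvergence away from a set of
codimension 4, assuming bounds on the degree and on the Futaki invariant.
They expected both bounds to follow from algebraic geometry. The limits were
shown to be $\mathbb{Q}$-Fano varieties in \cite{PSS}, and the assumption on
the Futaki invariant was removed in \cite{GPSS}. Recently, dimensional bounds
for the entropy and the scalar curvature were extended to noncompact solitons
in \cite{Zh} and \cite{LZ}.

Here we argue in the opposite direction, from solitons to boundedness. By the
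solution of the Hamilton-Tian conjecture \cite{Ba, CW} and its algebraic
form \cite{CSW, HL1, BLXZ}, every Fano manifold degenerates to a possibly
singular soliton. We estimate the potential of this soliton and carry the
estimate back to the manifold. Let $\alpha(M)$ denote Tian's
$\alpha$-invariant \cite{Ti}. Our main result is as follows.

\begin{theorem}\label{t1}
Let $M$ be a Fano manifold of complex dimension $n\geq2$. Then
$$c_1(M)^n\leq(n+1)^{3n^2},\qquad\alpha(M)\geq(n+1)^{-3n}.$$
\end{theorem}

Several comments are in order.

\begin{remark}
For each $n\geq3$ there is a Fano manifold with $c_1(M)^n\geq3^{n^2/6}$ and
$\alpha(M)\leq3^{-\lfloor n/3\rfloor}$; see \S 3.4. Thus the largest degree
of a Fano $n$-fold is $\exp(n^{2+o(1)})$, and the smallest
$\alpha$-invariant is $\exp(-n^{1+o(1)})$. We do not know whether the
factor $\log n$ between the exponents can be removed.
\end{remark}

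\begin{remark}
By the continuity method of \cite{Ti}, every Fano manifold therefore carries
a K\"ahler metric $\omega\in2\pi c_1(M)$ with
$Ric(\omega)\geq(n+1)^{-3n}\omega$. By \cite{AS} and
\cite[Example 1.8.23]{La}, it has a projective embedding of degree at most
$(n+1)^{3n^2+3n}$.
\end{remark}

\begin{remark}
The new ingredient is Proposition \ref{p31}. It extends to solitons the
volume inequality of Fujita \cite{Fu} and Liu \cite{Liu} for K-semistable
Fano varieties, see also \cite{BB}, and it follows their idea of counting
sections at one point. What we add is that, if the point is a maximum of the
potential, the count also bounds the maximum value. The principle that a
lower bound for a minimized volume implies boundedness was proved for
K-semistable Fano cones, without explicit constants, by Xu and Zhuang
\cite{XZ2}.
\end{remark}

In \S 2 we state what is needed about the soliton degeneration and bound its
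weighted volume from below. Theorem \ref{t1} is proved in \S 3. In \S 4 we
give explicit bounds for the potential, Futaki invariant and diameter of a
compact soliton, and we prove the sharp upper bound for Perelman's entropy
on Fano manifolds.

\section{Preliminaries about the soliton degeneration}

In this section $X$ is an $n$-dimensional $\mathbb{Q}$-Fano variety, that
is, a complex projective variety with klt singularities and $-K_X$ ample. Put
$V=(-K_X)^n$ and
$$\alpha(X)=\inf\{\lct(X,D)\,|\,0\leq D\sim_{\mathbb{Q}}-K_X\}.$$
For smooth $X$ this is Tian's invariant, by Demailly's appendix to
\cite{CS}. We fix a sufficiently divisible positive integer $r$, and write
$\mathsf{R}_m=H^0(X,-mK_X)$ for multiples $m$ of $r$.

\subsection{The weighted volume}

Let $v$ be a real valuation on $X$ with finite log discrepancy $A_X(v)$; the
trivial valuation is allowed. It filters $\mathsf{R}_m$ by the subspaces
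$F_v^\lambda\mathsf{R}_m=\{s\,|\,v(s)\geq\lambda\}$. The measures
$$\nu_{v,m}=\frac{n!}{m^n}\sum_\lambda\dim(\gr_v^\lambda\mathsf{R}_m)\,
\delta_{\lambda/m-A_X(v)}$$
on $\mathbb{R}$ have uniformly bounded supports and converge weakly to a
measure $\nu_v$ of mass $V$, cf. \cite{BLXZ}. Denote by $f$ the coordinate on
$\mathbb{R}$ and define
\begin{equation}\label{e21}
\W=\W(X)=\inf_v\int e^{-f}d\nu_v.
\end{equation}
Then $\log(\W/V)$ is the infimum of the functional $\tilde\beta$ of Han and
Li \cite{HL1}. Following Sun and J. Zhang \cite{SZ}, whose normalization may
differ by a dimensional factor, we call $\W$ the weighted volume.

\subsection{The degeneration}

We use the following theorem of Blum, Liu, Xu and Zhuang
\cite[Theorems 1.1 and 1.2]{BLXZ}. For smooth $X$ it describes the first of
the two degenerations produced by the K\"ahler-Ricci flow \cite{CSW, HL1}.
The second one will not be needed.

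\begin{theorem}\label{t21}
The infimum in (\ref{e21}) is attained by a unique valuation $v$. The domain
$S=\bigoplus_mS_m$, where $S_m=\bigoplus_\lambda\gr_v^\lambda\mathsf{R}_m$,
is finitely generated. The variety $Y=\Proj S$ is $\mathbb{Q}$-Fano and is
the central fiber of a special test configuration of $X$. The grading by
$\lambda$ defines an action of a torus $T$ on $Y$ and a vector field $\xi$,
and $(Y,\xi)$ is K-semistable.
\end{theorem}

From now on $v$ is this minimizer and $\nu=\nu_v$. The value of the integral
in (\ref{e21}) at $av$, $a>0$, is $\int e^{-af}d\nu$. It is minimal at $a=1$,
so
\begin{equation}\label{e22}
\int e^{-f}d\nu=\W,\qquad\int fe^{-f}d\nu=0.
\end{equation}

After enlarging $r$, we have $S_m=H^0(Y,-mK_Y)$ and $S$ is generated by
$S_r$. A nonzero $s\in\gr_v^\lambda\mathsf{R}_m$, $m>0$, is called
homogeneous, and we set $f(s)=\lambda/m-A_X(v)$. These are the eigenvectors
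of $T$. For homogeneous $s\in S_l$ and $s'\in S_m$,
\begin{equation}\label{e23}
f(ss')=\frac{lf(s)+mf(s')}{l+m}.
\end{equation}
Hence the largest and smallest values of $f(s)$ are attained in $S_r$. By
(\ref{e22}), the largest is nonnegative and the smallest is nonpositive. Put
\begin{equation}\label{e24}
\Lambda=\max_sf(s)\geq0,\qquad L=n+1+\Lambda.
\end{equation}
When $X$ carries a smooth soliton, $\Lambda$ is the maximum of its
normalized potential; see \S 4.

Let $w$ be a $T$-invariant valuation on $Y$ with $A_Y(w)<\infty$. Choose a
homogeneous basis $\{s_j\}$ of $S_m$ adapted to $w$, meaning that each
$F_w^\gamma S_m$ is spanned by a part of it. By the valuative criterion
\cite{HL2}, \cite[\S 4]{BLXZ}, the K-semistability of $(Y,\xi)$ gives
\begin{equation}\label{e25}
\lim_{m\rightarrow\infty}\frac{n!}{m^n}\sum_j\frac{w(s_j)}{m}e^{-f(s_j)}
\leq A_Y(w)\,\W.
\end{equation}

\subsection{The normalized volume}

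Let $p\in Y$ be a closed point. For a valuation $w$ centered at $p$, put
$$\vol(w)=\lim_{t\rightarrow\infty}\frac{n!}{t^n}
\dim\big(\OO_{Y,p}/\{w\geq t\}\big).$$
Li's normalized volume $\widehat{\vol}(p,Y)$ is the infimum of
$A_Y(w)^n\vol(w)$ \cite{Li}. The infimum is attained \cite{Bl}, the
minimizer is unique up to scaling \cite{XZ1}, and
$\widehat{\vol}(p,Y)\leq n^n$ \cite{LX}. Consequently, if $p$ is fixed by
$T$, there is a $T$-invariant valuation $w$ centered at $p$ with
\begin{equation}\label{e26}
A_Y(w)=n,\qquad\vol(w)=\theta(p):=n^{-n}\,\widehat{\vol}(p,Y)\leq1.
\end{equation}

\subsection{Bound the weighted volume from below}

The next lemma is the only step in the proof of Theorem \ref{t1} which uses
smoothness. It is an explicit algebraic counterpart of the entropy lower
bounds for smooth solitons in \cite{GPSS, Zh}.

\begin{lemma}\label{l21}
If $X$ is smooth, then $\W(X)\geq2^n(n+1)^{-2n}$.
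\end{lemma}
\begin{proof}
If $v$ is trivial, then $\W=V\geq1$. So assume that $A=A_X(v)>0$. The
half-line $\{f\leq0\}$ is closed, and weak convergence gives
\begin{equation}\label{e27}
\W\geq\nu\{f\leq0\}\geq\limsup_{m\rightarrow\infty}\frac{n!}{m^n}
\dim\big(\mathsf{R}_m/F_v^{mA}\mathsf{R}_m\big).
\end{equation}

Choose a closed point $x$ in the closure of the center of $v$, and let
$N=\frac{n(n+1)}{2}$. By Angehrn and Siu \cite{AS}, $K_X+(N+1)H$ is base
point free for any ample divisor $H$. Thus $-NK_X$ is ample and free, so the
Seshadri constant of $-K_X$ at $x$ is at least $1/N$. Fix
$0<\epsilon<1/N$ and put $k=\lfloor\epsilon m\rfloor$. For large $m$, the map
$\mathsf{R}_m\rightarrow\OO_{X,x}/\mathfrak{m}_x^k$ given by a local
trivialization is then surjective; see \cite[\S 5.1]{La} for both facts.

Let $\mathfrak{a}_m=\{h\in\OO_{X,x}\,|\,v(h)\geq mA\}$ and
$\mathfrak{q}_m=\mathfrak{a}_m+\mathfrak{m}_x^k$. Then
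$\mathsf{R}_m/F_v^{mA}\mathsf{R}_m$ surjects onto
$\OO_{X,x}/\mathfrak{q}_m$. Testing with $v$ gives
$\lct_x(\mathfrak{a}_m)\leq1/m$. The threshold of a sum of two ideals is at
most the sum of their thresholds \cite[\S 2]{DK}, so
$$\lct_x(\mathfrak{q}_m)\leq\frac{1}{m}+\frac{n}{k}.$$
By de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}, every
$\mathfrak{m}_x$-primary ideal $\mathfrak{q}$ at a smooth point satisfies
$n!\dim(\OO_{X,x}/\mathfrak{q})\geq n^n\lct_x(\mathfrak{q})^{-n}$. Inserting
this into (\ref{e27}) and letting $\epsilon\rightarrow1/N$, we get
$$\W\geq\Big(N+\frac{1}{n}\Big)^{-n}.$$
The lemma follows because $N+\frac{1}{n}\leq\frac{1}{2}(n+1)^2$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

We keep the notation of \S 2. Until the end of the proof, $X$ may be any
$\mathbb{Q}$-Fano variety. We first bound $L$ in terms of $\W$, and then
bound the $\alpha$-invariant and the degree in terms of $L$.

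\subsection{A maximum point of the potential}

Choose a homogeneous $\sigma\in S_r$ with $f(\sigma)=\Lambda$. Let $B$ be the
coordinate ring of the $T$-invariant affine open set
$\{\sigma\neq0\}\subset Y$. It is spanned by the eigenfunctions
$s/\sigma^{m/r}$ with $s\in S_m$ homogeneous. Give such a function the weight
\begin{equation}\label{e31}
\phi=m(\Lambda-f(s)).
\end{equation}
By (\ref{e23}) this defines a grading $B=\bigoplus_\phi B_\phi$, which is the
weight decomposition under $T$. Our choice of $\sigma$ ensures that
\emph{all the weights $\phi$ are nonnegative}.

Adding $\bigoplus_{\phi>0}B_\phi$ to a maximal ideal of $B_0$, we obtain the
ideal of a $T$-fixed closed point $p$. Let $w$ be the valuation at $p$ given
by (\ref{e26}). It is nonnegative on $B$, and its valuation ideals are
homogeneous. On the closed quadrant $Q=\{(x,y)\,|\,x,y\geq0\}$ consider the
measures
$$\mu_m=\frac{n!}{m^n}\sum_{\gamma,\phi}\dim(\gr_w^\gamma B_\phi)\,
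\delta_{(\gamma/m,\,\phi/m)}.$$

\begin{claim}\label{c31}
There is a measure $\pi$ on $[0,\infty)$ of mass at most $\theta(p)$ such
that, for every compactly supported continuous function $\Psi$ on $Q$,
\begin{equation}\label{e32}
\lim_{m\rightarrow\infty}\int_Q\Psi\,d\mu_m
=\int_{[0,\infty)}\int_0^\infty\Psi(x,cx)\,nx^{n-1}dx\,d\pi(c).
\end{equation}
\end{claim}
\begin{proof}
Fix $a,b>0$. For $t>0$, let $I_t\subset B$ be spanned by the functions
$h\in B_\phi$ with $aw(h)+b\phi\geq t$. This is an ideal contained in
$\mathfrak{m}_p$ and containing $\{w\geq t/a\}$, so it is
$\mathfrak{m}_p$-primary. Moreover $I_tI_{t'}\subset I_{t+t'}$. For such a
graded family of ideals at a point of a variety, the limit
$$C(a,b)=\lim_{t\rightarrow\infty}\frac{n!}{t^n}\dim(B/I_t)$$
exists and is finite \cite{Cu}. Therefore
$$\mu_m\{ax+by<t\}=\frac{n!}{m^n}\dim(B/I_{mt})\longrightarrow C(a,b)t^n,$$
and the left side is bounded by a constant times $(1+t)^n$, uniformly in $m$.
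By dominated convergence,
$$\int_Qe^{-ax-by}d\mu_m=\int_0^\infty e^{-t}\mu_m\{ax+by<t\}\,dt
\longrightarrow n!\,C(a,b).$$

The same uniform bound shows that the $\mu_m$ are precompact in the vague
topology, and that each limit has Laplace transform $n!\,C(a,b)$. Hence
$\mu_m$ converges vaguely to a measure $\mu$. The function $C$ is
homogeneous of degree $-n$, so $\mu(tE)=t^n\mu(E)$ for all Borel sets $E$
and $t>0$.

The set $\{x<t\}$ is open in $Q$, so
$$\mu\{x<t\}\leq\liminf_{m\rightarrow\infty}\mu_m\{x<t\}=\theta(p)t^n.$$
In particular $\mu\{x=0\}=0$. Define $\pi(U)=\mu\{0<x<1,\ y/x\in U\}$. Its
mass is at most $\theta(p)$, and by homogeneity
$\mu\{0<x<t,\ y/x\in U\}=t^n\pi(U)$. This proves (\ref{e32}).
\end{proof}

\subsection{The counting argument}

We come to the main estimate.

\begin{proposition}\label{p31}
For any $n$-dimensional $\mathbb{Q}$-Fano variety $X$, with $p$ as above,
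\begin{equation}\label{e33}
\W(X)\leq\theta(p)\,(n+1)^n\min\Big\{1,\frac{n+2}{L}\Big\}.
\end{equation}
Moreover, $\W(X)=(n+1)^n$ if and only if $X\cong\PP^n$.
\end{proposition}
\begin{proof}
Let $\{s_j\}$ be a homogeneous basis of $S_m$ adapted to $w$. Put
$x_j=w(s_j)/m$ and $y_j=\Lambda-f(s_j)$. Since $A_Y(w)=n$, the identities
(\ref{e22}) and the inequality (\ref{e25}) combine to give
\begin{eqnarray}
\W&\leq&\lim_{m\rightarrow\infty}\frac{n!}{m^n}\sum_j
\big(1+f(s_j)+n-x_j\big)e^{-f(s_j)}\nonumber\\
&=&\lim_{m\rightarrow\infty}\frac{n!}{m^n}\sum_j
(L-x_j-y_j)\,e^{y_j-\Lambda}.\label{e34}
\end{eqnarray}
Each term of the last sum is at most $\Psi(x_j,y_j)$, where
$$\Psi(x,y)=\max\{L-x-y,0\}\,e^{y-\Lambda}.$$
This function is nonnegative, continuous and compactly supported on $Q$.

The section $\sigma$ does not vanish at $p$. So the injection
$S_m\rightarrow B$, $s\mapsto s/\sigma^{m/r}$, preserves $w$, and it induces
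an injection of the graded spaces associated to $w$. In view of (\ref{e31}),
this means that
$$\frac{n!}{m^n}\sum_j\delta_{(x_j,y_j)}\leq\mu_m.$$
From (\ref{e34}) and Claim \ref{c31} we conclude that
$\W\leq\int J(c)\,d\pi(c)$, where
$$J(c)=\int_0^{L/(1+c)}\big(L-(1+c)x\big)e^{cx-\Lambda}\,nx^{n-1}dx.$$

To estimate $J(c)$, substitute
$$x=z\beta,\qquad z=\frac{L}{q},\qquad q=1+c\beta,\qquad0\leq\beta\leq1.$$
Then
$$dx=\frac{z}{q}\,d\beta,\qquad L-(1+c)x=z(1-\beta),\qquad
cx-\Lambda=n+1-z.$$
It follows that
\begin{equation}\label{e35}
J(c)=\int_0^1\frac{1}{q}\,h\Big(\frac{L}{q}\Big)\,d\rho(\beta),\qquad
h(z)=\frac{z^{n+1}e^{n+1-z}}{n+1},
\end{equation}
where $d\rho=n(n+1)\beta^{n-1}(1-\beta)d\beta$ is a probability measure.

The maximum of $h$ is $(n+1)^n$, attained only at $z=n+1$. Since $c\geq0$, we
have $q\geq1$, and so $J(c)\leq(n+1)^n$. The maximum of $zh(z)$ is attained
at $z=n+2$, which gives
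$$L\,J(c)\leq\frac{(n+2)^{n+2}}{e(n+1)}\leq(n+2)(n+1)^n,$$
because $(1+\frac{1}{n+1})^{n+1}\leq e$. As $\pi$ has mass at most
$\theta(p)$, this proves (\ref{e33}).

Suppose that $\W=(n+1)^n$. Then the integrand in (\ref{e35}) must equal
$(n+1)^n$ for some $c$ and $\beta$. This forces $q=1$ and $L=n+1$, that is,
$\Lambda=0$. Now $\nu$ is supported in $\{f\leq0\}$, so (\ref{e22}) gives
$\nu=V\delta_0$ and $\W=V$. Thus the trivial valuation is the minimizer. By
Theorem \ref{t21}, $X=Y$ is K-semistable of degree $(n+1)^n$, and the only
such variety is $\PP^n$ \cite{Fu, Liu}. Conversely, the minimizer of a
K-semistable variety is trivial \cite{HL1}, so $\W(\PP^n)=(n+1)^n$.
\end{proof}

\subsection{Bound the $\alpha$-invariant and the degree}

When $\Lambda=0$, the first inequality below is the bound
$\alpha\geq\frac{1}{n+1}$ of Fujita and Odaka \cite{FO}. We insert weights
into their argument.

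\begin{lemma}\label{l31}
For any $n$-dimensional $\mathbb{Q}$-Fano variety $X$,
$$\alpha(X)\geq\frac{1}{L},\qquad V\leq\Big(\frac{eL}{n}\Big)^n\W.$$
\end{lemma}
\begin{proof}
For a $T$-invariant subspace $E\subset S_m$, write
$|E|=\frac{n!}{m^n}\sum e^{-f(s')}$, where $s'$ runs over a homogeneous basis
of $E$. This quantity is monotone in $E$. Fix a homogeneous $s\in S_l$ and
$0<t<1$, and put
$$E_m(t)=s^kS_{m-kl}\subset S_m,\qquad k=\lceil tm/l\rceil.$$
Since $S$ is a domain, (\ref{e23}) gives
\begin{equation}\label{e36}
\lim_{m\rightarrow\infty}|E_m(t)|=(1-t)^n\int e^{-tf(s)-(1-t)f}d\nu.
\end{equation}

First take $s$ with $f(s)\leq0$, and $1-t=n/L$. Since
$|E_m(t)|\leq|S_m|\rightarrow\W$, we obtain
$$\W\geq\Big(\frac{n}{L}\Big)^ne^{-n\Lambda/L}\,V
\geq\Big(\frac{n}{eL}\Big)^nV.$$
This is the second inequality.

Next let $s$ be any homogeneous element. By (\ref{e22}) and
$e^{tf}\geq1+tf$, we have $\int e^{-(1-t)f}d\nu\geq\W$. So the limit
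(\ref{e36}) is at least
$$(1-t)^ne^{-t\Lambda}\,\W\geq(1-t)^{n+\Lambda}\,\W.$$
Put $D=\frac{1}{l}\{s=0\}$. Working on a $T$-equivariant log resolution, we
find a $T$-invariant divisorial valuation $w'$ with
$\lct(Y,D)=A_Y(w')/w'(D)$. Observe that
$E_m(t)\subset F_{w'}^{mtw'(D)}S_m$. By (\ref{e25}) and Fatou's lemma,
\begin{eqnarray}
A_Y(w')\,\W&\geq&\lim_{m\rightarrow\infty}\int_0^\infty
|F_{w'}^{m\tau}S_m|\,d\tau\nonumber\\
&\geq&w'(D)\,\W\int_0^1(1-t)^{n+\Lambda}dt=\frac{w'(D)\,\W}{L}.\nonumber
\end{eqnarray}
Thus $\lct(Y,D)\geq1/L$.

The divisor of an arbitrary section of $S_l$ specializes, under a general
one-parameter subgroup of $T$, to the divisor of a homogeneous section.
Likewise, an effective divisor $D\sim_{\mathbb{Q}}-K_X$ on $X$ specializes,
in the test configuration of Theorem \ref{t21}, to an effective divisor
$D_0\sim_{\mathbb{Q}}-K_Y$. The log canonical threshold does not increase
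under specialization, by inversion of adjunction. Hence
$\alpha(X)\geq\alpha(Y)\geq1/L$.
\end{proof}

It remains to put the three estimates together.

\begin{proof}[Proof of Theorem \ref{t1}]
Take $X=M$. Proposition \ref{p31} gives $L\W\leq(n+2)(n+1)^n$. Since
$n+2\leq2^n$ for $n\geq2$, Lemma \ref{l21} yields
\begin{equation}\label{e37}
L\leq\frac{n+2}{2^n}(n+1)^{3n}\leq(n+1)^{3n}.
\end{equation}
By Lemma \ref{l31}, $\alpha(M)\geq(n+1)^{-3n}$ and
$$c_1(M)^n\leq\Big(\frac{e}{n}\Big)^n(L\W)L^{n-1}
\leq\Big(\frac{2e(n+1)}{n}\Big)^nL^{n-1}\leq9^nL^{n-1}.$$
As $9\leq(n+1)^3$, the right side is at most $(n+1)^{3n^2}$.
\end{proof}

\subsection{Examples of large degree}

The following towers are a variant of the projective bundle examples of
Batyrev and Debarre, cf. \cite{De}.

\begin{proposition}\label{p32}
For each $n\geq3$ there is a toric Fano manifold $M$ of dimension $n$ with
$c_1(M)^n\geq3^{n^2/6}$ and $\alpha(M)\leq3^{-\lfloor n/3\rfloor}$.
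\end{proposition}
\begin{proof}
Let $X_1=\PP^3$, with hyperplane class $H_1$. Inductively, let $X_{j+1}$ be
the bundle of one-dimensional quotients of $\OO^{\oplus3}\oplus\OO(3H_j)$
over $X_j$, with tautological class $H_{j+1}$. We omit pull-backs from the
notation. Each $X_k$ is toric of dimension $3k$, each $H_j$ is base point
free, and
$$-K_{X_k}=4H_k+H_{k-1}+\cdots+H_1.$$
A curve of degree zero for all the $H_j$ would map to a point in
$X_1,X_2,\dots,X_k$ successively, which is absurd. So $X_k$ is Fano.

The relation $H_{j+1}^3(H_{j+1}-3H_j)=0$ shows that the top
self-intersection of $H_{j+1}$ on $X_{j+1}$ is $3^{3j}$ times that of $H_j$
on $X_j$. Hence $H_k^{3k}=3^{3k(k-1)/2}$. Write $n=3k+i$ with $0\leq i\leq2$,
and let $M=X_k\times\PP^i$. Since $64>3^{7/2}$,
$$c_1(M)^n\geq64^k\,3^{3k(k-1)/2}(i+1)^i\geq3^{3k^2/2+ki+i^2/6}=3^{n^2/6}.$$
Finally, each class $H_{j+1}-3H_j$ is effective. So
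$-K_M-4\cdot3^{k-1}H_1$ is effective, and $\alpha(M)\leq3^{-k}$.
\end{proof}

\section{On K\"ahler-Ricci solitons and Perelman's entropy}

We now translate the above estimates into differential geometry. Let
$(M,\omega,u)$ be a compact solution of (\ref{e12}), normalized by
$\int_Mue^{-u}\omega^n=0$. Write $R=g^{i\bar j}R_{i\bar j}$ and
$|\nabla u|^2=g^{i\bar j}u_iu_{\bar j}$. We have the standard relations, cf.
\cite[\S 2]{TZ},
\begin{equation}\label{e41}
R>0,\qquad R+|\nabla u|^2=u+n.
\end{equation}
The next theorem, together with Theorem \ref{t1}, gives explicit values for
the constants assumed in \cite{TZ} and shown to exist in \cite{KMM, GPSS}.

\begin{theorem}\label{t41}
Every compact shrinking K\"ahler-Ricci soliton of dimension $n\geq2$
satisfies
$$0<u+n=R+|\nabla u|^2\leq(n+1)^{3n},\qquad\diam(M)\leq11(n+1)^{3n/2}.$$
Its Futaki invariant satisfies
$$(2\pi)^{-n}\int_M|\nabla u|^2\omega^n\leq(n+1)^{3n^2+3n}.$$
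\end{theorem}
\begin{proof}
A Fano manifold with a soliton is K-semistable with respect to the soliton
vector field \cite{BW}. By \cite{HL1}, the minimizer $v$ is then the
valuation induced by this vector field. So $Y=M$, and $\nu$ is the
Duistermaat-Heckman measure $u_*\big((2\pi)^{-n}\omega^n\big)$. In
particular $\max u=\Lambda$. The bounds for $u+n$ and for the Futaki
invariant now follow from (\ref{e37}), (\ref{e41}) and Theorem \ref{t1}.

The underlying Riemannian metric satisfies $Ric+\Hess(u)=g$ and
$|du|_g^2=2|\nabla u|^2\leq2L$. Along a minimizing geodesic of length
$\ell$, apply the second variation formula with
$\varphi(s)=\sin(\pi s/\ell)$:
$$\frac{(2n-1)\pi^2}{2\ell}\geq\int_0^\ell\varphi^2(1-u'')\,ds
=\frac{\ell}{2}+\int_0^\ell(\varphi^2)'u'\,ds
\geq\frac{\ell}{2}-2\sqrt{2L}.$$
Since $2n-1\leq2L$, this gives $\ell\leq(4+\pi)\sqrt{2L}\leq11\sqrt{L}$.
\end{proof}

Next let $M$ be any Fano manifold, and let $g$ be a K\"ahler metric in
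$2\pi c_1(M)$. Perelman's entropy $\mu(g,\frac12)$ is the infimum of
$$\int_M(R+|\nabla\psi|^2+\psi-2n)(2\pi)^{-n}e^{-\psi}dv$$
over all $\psi$ with $\int_M(2\pi)^{-n}e^{-\psi}dv=1$. Dervan and
Sz\'ekelyhidi \cite{DS} showed that along any normalized K\"ahler-Ricci flow
$g(t)$ in this class the entropy tends to its supremum, and they computed the
supremum algebraically. Combined with \cite{HL1}, their formula reads
\begin{equation}\label{e42}
\lim_{t\rightarrow\infty}\mu(g(t),\tfrac12)=\sup_g\mu(g,\tfrac12)
=\log\frac{\W(M)}{n!\,e^n}.
\end{equation}

\begin{theorem}\label{t42}
Let $M$ be a Fano manifold of dimension $n$. Every K\"ahler metric $g$ in
$2\pi c_1(M)$ satisfies
$$\mu(g,\tfrac12)\leq\log\frac{(n+1)^n}{n!\,e^n},$$
with equality if and only if $(M,g)$ is $\PP^n$ with a Fubini-Study metric.
Along the normalized K\"ahler-Ricci flow starting at $g$,
$$\lim_{t\rightarrow\infty}\mu(g(t),\tfrac12)
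\geq\log\frac{2^n}{(n+1)^{2n}\,n!\,e^n}.$$
\end{theorem}
\begin{proof}
The two inequalities follow from (\ref{e42}), Proposition \ref{p31} and Lemma
\ref{l21}. If equality holds in the first, then $M\cong\PP^n$ and the entropy
is constant along the flow starting at $g$. By Perelman's monotonicity
formula \cite{Pe}, $g$ is a soliton. By the uniqueness theorem of Tian and
Zhu \cite{TZhu}, it is a Fubini-Study metric. Conversely, such a metric is
stationary under the flow, so it gives equality by (\ref{e42}).
\end{proof}

Two remarks conclude the paper.

\begin{remark}
Exponential growth in Theorem \ref{t41} cannot be avoided. The manifolds of
Proposition \ref{p32} carry solitons, by Wang and Zhu \cite{WZ}. For them,
Lemma \ref{l31} gives $\max R=L-1\geq3^{\lfloor n/3\rfloor}-1$. By
(\ref{e41}) the function $\sqrt{2(u+n)}$ is $1$-Lipschitz, so their diameter
is at least $\sqrt{2(L-1)}-\sqrt{2n}$.
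\end{remark}

\begin{remark}
For K\"ahler-Einstein metrics, the upper bound in Theorem \ref{t42} is
Fujita's theorem \cite{Fu}. The inequality $\W\leq(n+1)^n$ alone would also
follow by applying the local inequality
$\widehat{\vol}\leq d^{d-1}\,\mathrm{mld}$, in dimension $d=n+1$, to the
anticanonical cone. We recall the latter as a question of C. Li and Z. Zhou,
with an answer announced by J. Han; we have not checked this attribution and
make no use of that inequality. Theorem \ref{t1} depends instead on the
factor $(n+2)/L$ in (\ref{e33}).
\end{remark}

\begin{thebibliography}{BLXZ}

\bibitem[AS]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point
separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[Ba]{Ba} R. Bamler, \emph{Convergence of Ricci flows with bounded
scalar curvature}, Ann. of Math. 188 (2018).

\bibitem[BB]{BB} R. Berman and B. Berndtsson, \emph{The volume of
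K\"ahler-Einstein Fano varieties and convex bodies}, J. Reine Angew. Math.
723 (2017).

\bibitem[BW]{BW} R. Berman and D. Witt Nystr\"om, \emph{Complex optimal
transport and the pluripotential theory of K\"ahler-Ricci solitons},
arXiv:1401.8264.

\bibitem[Bl]{Bl} H. Blum, \emph{Existence of valuations with smallest
normalized volume}, Compos. Math. 154 (2018).

\bibitem[BLXZ]{BLXZ} H. Blum, Y. Liu, C. Xu and Z. Zhuang, \emph{The
existence of the K\"ahler-Ricci soliton degeneration}, Forum Math. Pi 11
(2023).

\bibitem[Ca]{Ca} F. Campana, \emph{Connexit\'e rationnelle des vari\'et\'es
de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[CS]{CS} I. Cheltsov and K. Shramov, \emph{Log canonical thresholds
of smooth Fano threefolds}, with an appendix by J.-P. Demailly, Russian Math.
Surveys 63 (2008).

\bibitem[CSW]{CSW} X. Chen, S. Sun and B. Wang, \emph{K\"ahler-Ricci flow,
K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).

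\bibitem[CW]{CW} X. Chen and B. Wang, \emph{Space of Ricci flows (II), Part
B: Weak compactness of the flows}, J. Differential Geom. 116 (2020).

\bibitem[Cu]{Cu} S. D. Cutkosky, \emph{Asymptotic multiplicities of graded
families of ideals and linear series}, Adv. Math. 264 (2014).

\bibitem[De]{De} O. Debarre, \emph{Fano varieties}, in Higher dimensional
varieties and rational points, Bolyai Soc. Math. Stud. 12, Springer, 2003.

\bibitem[dFEM]{dFEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a},
\emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. 13
(2004).

\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of
complex singularity exponents and K\"ahler-Einstein metrics on Fano
orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[DS]{DS} R. Dervan and G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci
flow and optimal degenerations}, J. Differential Geom. 116 (2020).

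\bibitem[Fu]{Fu} K. Fujita, \emph{Optimal bounds for the volumes of
K\"ahler-Einstein Fano manifolds}, Amer. J. Math. 140 (2018).

\bibitem[FO]{FO} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano
varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[GPSS]{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm,
\emph{Compactness of K\"ahler-Ricci solitons on Fano manifolds}, Pure Appl.
Math. Q. 18 (2022).

\bibitem[HL1]{HL1} J. Han and C. Li, \emph{Algebraic uniqueness of
K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties},
Geom. Topol. 28 (2024).

\bibitem[HL2]{HL2} J. Han and C. Li, \emph{On the Yau-Tian-Donaldson
conjecture for generalized K\"ahler-Ricci soliton equations}, Comm. Pure
Appl. Math. 76 (2023).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties},
Springer, 1996.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rational
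connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36
(1992).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem[Li]{Li} C. Li, \emph{Minimizing normalized volumes of valuations},
Math. Z. 289 (2018).

\bibitem[LZ]{LZ} Y. Li and J. Zhang, \emph{Scalar curvature bounds and
tangent cones for K\"ahler-Ricci shrinkers}, arXiv:2610.05643.

\bibitem[Liu]{Liu} Y. Liu, \emph{The volume of singular K\"ahler-Einstein
Fano varieties}, Compos. Math. 154 (2018).

\bibitem[LX]{LX} Y. Liu and C. Xu, \emph{K-stability of cubic threefolds},
Duke Math. J. 168 (2019).

\bibitem[Na]{Na} A. Nadel, \emph{The boundedness of degree of Fano varieties
with Picard number one}, J. Amer. Math. Soc. 4 (1991).

\bibitem[Ni]{Ni} B. Nill, \emph{Volume and lattice points of reflexive
simplices}, Discrete Comput. Geom. 37 (2007).

\bibitem[Pe]{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow
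and its geometric applications}, arXiv:math/0211159.

\bibitem[PSS]{PSS} D. H. Phong, J. Song and J. Sturm, \emph{Degeneration of
K\"ahler-Ricci solitons on Fano manifolds}, Univ. Iagel. Acta Math. 52
(2015).

\bibitem[SZ]{SZ} S. Sun and J. Zhang, \emph{K\"ahler-Ricci shrinkers and Fano
fibrations}, arXiv:2410.09661.

\bibitem[Ti]{Ti} G. Tian, \emph{On K\"ahler-Einstein metrics on certain
K\"ahler manifolds with $C_1(M)>0$}, Invent. Math. 89 (1987).

\bibitem[TZ]{TZ} G. Tian and Z. L. Zhang, \emph{Degeneration of
K\"ahler-Ricci solitons}, Int. Math. Res. Not. (2012).

\bibitem[TZhu]{TZhu} G. Tian and X. Zhu, \emph{A new holomorphic invariant
and uniqueness of K\"ahler-Ricci solitons}, Comment. Math. Helv. 77 (2002).

\bibitem[WZ]{WZ} X.-J. Wang and X. Zhu, \emph{K\"ahler-Ricci solitons on
toric manifolds with positive first Chern class}, Adv. Math. 188 (2004).

\bibitem[XZ1]{XZ1} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of
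the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem[XZ2]{XZ2} C. Xu and Z. Zhuang, \emph{Boundedness of log Fano cone
singularities and discreteness of local volumes}, arXiv:2404.17134.

\bibitem[Zh]{Zh} J. Zhang, \emph{Some uniform estimates for K\"ahler-Ricci
shrinkers}, arXiv:2608.30779.

\end{thebibliography}

\end{document}
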